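\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\flux}{\operatorname{flux}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Arnold Diffusion to Collision in the Spatial Three-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
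The almost-collision orbits of the spatial three-body problem, predicted by C.~Marchal and constructed by L.~Zhao, occupy a thin part of the lunar region. We show that collisions can be reached from all of this region. For a star, a planet and a lighter inner planet, every open set of inner ellipses contains initial conditions which lead to a collision with the star, provided the ratio of the semi major axes, and then the masses, are small enough. The initial orbits may be as nearly circular and coplanar as one wishes. More generally, any two open sets which meet the same component of a regular level of the quadrupolar Hamiltonian are joined by a solution. The motions are obtained by Arnold diffusion along a mean motion resonance, without any numerical verification.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Collision orbits in the lunar region}
The collision orbits of the three-body problem have measure zero, but their closure is large. It has positive measure, because it contains invariant tori punctured by collisions. Such tori were found by Chenciner and Llibre \cite{CL} in the restricted problem, by F\'ejoz \cite{Fejoz} in the planar problem, and by Zhao \cite{Zhao} in the spatial problem, where they had been predicted by Marchal \cite{Marchal}. Whether the closure has interior points is a question of Siegel and Alekseev (see \cite{Alekseev,GKZ}). Guardia, Kaloshin and Zhang \cite{GKZ} gave an asymptotic answer for the planar circular restricted problem: as the mass ratio tends to zero, collisions with the small primary become dense in an open set of orbits crossing its orbit.

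In the lunar region, where the third body is far from the other two, the picture suggested by averaging is quite different. The inner angular momentum has an almost constant component normal to the outer orbit \cite{Kozai,LZ}. The doubly averaged system has two degrees of freedom, and its KAM tori separate its energy levels. It therefore produces collisions only if this component is small from the outset, as it is on the tori of \cite{Zhao}. The purpose of this article is to show that this obstruction does not exist in the three-body problem itself.

We describe the inner ellipse by its eccentricity vector $\be$ and its angular momentum $\bj$, normalized to have length $1$ on circular orbits. Both are written in the frame of the outer ellipse, with the $x$-axis towards the pericentre and the $z$-axis along the angular momentum. They range over
$$\Sigma=\{w=(\bj,\be)\in\R^3\times\R^3:\ \bj\cdot\be=0,\ |\bj|^2+|\be|^2=1\}\cong S^2\times S^2 .$$
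The quadrupolar Hamiltonian is
$$h=j_z^2+2|\be|^2-5e_z^2 .$$
Let $a_1,a_2$ be the semi major axes and $e_2$ the outer eccentricity.

\begin{theo}\label{T1}
Fix $e_*\in(0,1)$, $\epsilon_0>0$ and a non-empty open set $U\subset\Sigma$. For every large enough integer $N$ and every $\nu\in(0,N^{-2/3}]$, there are $\mu_0,t_0>0$ with the following property. If $0<\mu<\mu_0$, the spatial three-body problem with masses $(m_0,m_1,m_2)=(1,\nu\mu,\mu)$ has a solution which starts with $w\in U$ and ends, before the time $t_0/\mu$, in a collision of the bodies $0$ and $1$. Along this solution,
\begin{equation}\label{elements}
|e_2-e_*|<\epsilon_0,\qquad |N^{2/3}a_1/a_2-1|<\epsilon_0 .
\end{equation}
\end{theo}

\begin{theo}\label{T2}
Let $U,U'\subset\Sigma$ be open sets which meet the same connected component of a regular level of $h$. With the same quantifiers as in Theorem \ref{T1}, there is a collisionless solution satisfying \eqref{elements} along which $w$ goes from $U$ to $U'$ in a time less than $t_0/\mu$.
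\end{theo}

The ratio of two consecutive numbers $N^{-2/3}$ tends to $1$, and during one outer revolution the two mean anomalies come $O(1/N)$-close to any given values. Thus Theorem \ref{T1} says that collision orbits are asymptotically dense with respect to all the orbital elements. Theorem \ref{T2} is a quasi-ergodic statement on the levels of $h$. For instance, two planets on nearly circular, coplanar and prograde orbits can evolve until the inner one falls into the star, or until it moves on a nearly circular, coplanar and \emph{retrograde} orbit. If the star has a positive radius, the collisions happen for an open set of initial conditions.

These motions are examples of the instability which Arnold \cite{Arnold} conjectured for the three-body problem. The closest earlier work is that of F\'ejoz, Guardia, Kaloshin and Rold\'an \cite{FGKR}, continued in \cite{GKMR}. They obtain a drift of the eccentricity over a definite interval, along two mean motion resonances of the planar elliptic restricted problem, under hypotheses checked numerically. Capi\'nski and Gidea \cite{CG} give a computer assisted proof of a transfer of energy in a full three-body problem. Analytic proofs are available near parabolic motions \cite{DKRS,GPS,GP}. For elliptic motions, Clarke, F\'ejoz and Guardia \cite{CFG} treat four bodies, with a large mutual inclination of the two inner planets. Here there are three bodies, the motions stay elliptic, and the initial inner ellipse is arbitrary.

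\begin{rem}
We do not prove that collision orbits are dense in an open set for fixed masses, so the question of Siegel and Alekseev is not settled. Also, unlike in \cite{Zhao}, the masses are not arbitrary, and we give no estimate of $\mu_0$.
\end{rem}

\subsection{Outline of the proof}
Near the resonance $N:1$ between the mean motions, the system is a pendulum whose potential depends on the slow variable $w$. Slow crossings of its separatrix are a known source of chaos \cite{Wisdom,Neishtadt,Bolotin}. As in \cite{BG}, we steer $w$ by switching between different motions of the fast system. We shall
\begin{enumerate}
\item compute the amplitude of the resonance, which turns out to be governed by the foci of the projection of the inner ellipse on the outer plane (Section \ref{SNF} and Appendix \ref{App});
\item follow these foci under the quadrupolar flow (Section \ref{SQ});
\item define slow paths along which the pendulum alternately rests at its saddle and rotates (Section \ref{SA});
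\item prove that such paths reach almost all of an energy shell (Section \ref{ST});
\item shadow these paths by true solutions, and find a collision between two of them (Section \ref{SS}).
\end{enumerate}
Step (4) uses conservation of volume, in the spirit of \cite{Moeckel,GLS}. The difficulty is that the amplitude has zeros, where the saddle is lost, so there is no invariant normally hyperbolic manifold to which Poincar\'e recurrence could be applied. We let the pendulum rotate near the zeros, and we prove that the flux of the paths which cannot be brought back to the saddle is much smaller than the flux created by steering.

\section{Hamiltonian formalism}

\subsection{Jacobi decomposition}
Let $Q_1$ join the body $0$ to the body $1$, and let $Q_2$ join their centre of mass to the body $2$. After reduction by translations, the Hamiltonian is the sum of two Keplerian Hamiltonians and of a function of the positions,
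$$F_{pert}=-m_1m_2\bigl(R+O(\mu)\bigr),\qquad R=\frac1{|Q_2-Q_1|}-\frac1{|Q_2|}-\frac{Q_1\cdot Q_2}{|Q_2|^3},$$
which is analytic at $Q_1=0$. We denote by $l_1,l_2$ the mean anomalies and by $L_1,L_2$ their conjugate actions. We work near
$$a_2=1,\qquad a_1=\alpha:=N^{-2/3},$$
and fix the length of the total angular momentum at $\mu\sqrt{1-e_*^2}$. As $L_1/L_2$ is of order $\nu\sqrt\alpha\le1/N$, the outer eccentricity is then an analytic function $e_2=e_*+O(1/N)$ of $w$.

\subsection{The secular space}
After reduction by rotations, the pairs of ellipses with these semi major axes and this angular momentum are parametrized by $\Sigma$. Divided by $L_1$, the reduced symplectic form differs from the standard form of the space of inner ellipses by an analytic multiple of $dj_x\wedge dj_y$ of size $O(1/N)$. We write $X_f$ for the Hamiltonian vector field of a function $f$ on $\Sigma$, and $\vol$ for the Liouville measure. Let
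$$j_+=j_x+ij_y,\qquad e_+=e_x+ie_y,\qquad \Sigma_*=\{\be\ne0,\ j_+\ne0\}.$$
Above $\Sigma_*$, the Delaunay variables after elimination of the nodes are canonical coordinates of the reduced problem. The complement of $\Sigma_*$ has codimension $2$.

Until Section \ref{SS}, the positive constants $c,C$ are independent of $N$ and $\nu$, and limits $N\to\infty$ are taken along arbitrary sequences with $0<\nu\le\alpha$.

\section{Normal Forms}\label{SNF}

\subsection{Averaging}
Put $\sigma=l_1-Nl_2$. Take the mean of $R$ along the closed Keplerian orbit with a given value of $\sigma$, divide it by $\frac38\alpha^2(1-e_*^2)^{-3/2}$, and add $\frac13$. The result is
$$W(\sigma,w)=W_0(w)+V(\sigma,w),\qquad V=\sum_{k\ne0}c_k(w)\,\ee^{ik\sigma}.$$
By the Legendre expansion, $W_0=h+O(\alpha)$ on a fixed complex neighbourhood of $\Sigma$. An analytic origin for $l_1$ exists only locally on $\Sigma$, and changing it translates $\sigma$. All estimates refer to a fixed finite set of such local choices.

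We use a slow time $\tau$, proportional to $\mu t$, in which the averaged equation is $\dot w=X_W$. The following form of first order averaging holds up to degenerate inner ellipses (compare \cite[Section 4]{Zhao}).

\begin{lem}\label{Lav}
Fix $\tau_0,d>0$. Let $N$ be large, and then $\mu$ small. Consider a solution starting with $(a_1,a_2)=(\alpha,1)+O(\sqrt\mu)$. For $|\tau|\le\tau_0$, and as long as there is no collision, $a_1/\alpha$ and $a_2$ are $d$-close to $1$, and $w$ is $d$-close to the orbit of $X_h$ with the same initial point.
\end{lem}
\begin{proof}
The derivatives of $\bj$, $\be$ and $a_1$ are affine in the inner velocity, with coefficients $O(\mu)$ which are smooth in the positions. The length of the inner orbit is bounded. Hence these elements vary by $O(\mu)$ during one outer revolution, and their increments can be computed to first order along Keplerian motions, uniformly in $|\be|\le1$. As $N\to\infty$, the mean rates in the time $\tau$ converge to the double averages of the quadrupolar terms. These are $X_h$ for $w$ and $0$ for $a_1/\alpha$. The rates of the outer elements are $O(\nu\sqrt\alpha)$. Gronwall's lemma concludes.
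\end{proof}

For fixed $N$ and $\nu$ we need a more precise description. Scale the deviations of $L_1/\mu$ and $L_2/\mu$ from the resonance by $\sqrt\mu$, and remove the only fast angle $l_2$ by finitely many steps of averaging \cite[Chapter 6]{AKN}. The action $NL_1+L_2$ is then constant to any required order, and we give it its resonant value. For bounded $p$, above any compact subset of $\Sigma_*$, the equations become
\begin{equation}\label{NF}
\sigma'=\partial_pK+O(\varepsilon^3),\qquad p'=-\partial_\sigma K+O(\varepsilon^3),\qquad w'=\varepsilon X_K+O(\varepsilon^3).
\end{equation}
Here $\varepsilon$ is a constant multiple of $\sqrt\mu$, the prime is the derivative with respect to $\tau/\varepsilon$, and
$$K(\sigma,p,w;\varepsilon)=\tfrac12p^2+W(\sigma,w)+O(\varepsilon)$$
is smooth. The change of variables tends to the identity as $\varepsilon\to0$.

\subsection{The amplitude of the resonance}
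The projection of the inner ellipse on the outer plane, scaled by $1/a_1$, has the foci
$$f_\pm=-e_+\pm\sqrt D,\qquad D=e_+^2-j_+^2 .$$
On a complex neighbourhood of $\Sigma$, define
$$\varphi=\max(\Re f_+,\Re f_-),\qquad \cZ=\{\varphi>0,\ \Re\sqrt D\ne0\}.$$
On $\cZ$, we call $f$ the focus with the larger real part. Let
$$\kappa=\frac{\sqrt{1-e_*^2}}{e_*},\qquad \xi=\operatorname{arccosh}\frac1{e_*}-\sqrt{1-e_*^2}>0,\qquad s=\kappa N^{1/3},\qquad\delta=\ee^{-N\xi}.$$
Notice that $\log(1/\delta)$ is a constant multiple of $s^3$.

\begin{prop}\label{Pamp}
On a fixed complex neighbourhood of $\Sigma$, as $N\to\infty$:
\begin{enumerate}
\item $|c_k|\le(\delta\ee^{Cs})^{|k|}$ for all $k\neq0$;
\item $|c_1|\le\delta\exp\bigl(s\max(\varphi,0)+o(s)\bigr)$, uniformly;
\item near each point of $\cZ$ we have $c_1=\delta s^2\ee^{sf}b_N$, where $b_N$ and $1/b_N$ are analytic and uniformly bounded.
\end{enumerate}
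\end{prop}

The proof is in Appendix \ref{App}. Derivatives are estimated by Cauchy's inequalities. In particular, the amplitude $A=2|c_1|$ satisfies
\begin{equation}\label{dlogA}
d\log A=s\,d\varphi+O(1)\qquad\text{on compact subsets of }\cZ\cap\Sigma .
\end{equation}

\section{Dynamics of the Quadrupolar System}\label{SQ}

\subsection{The phase portrait}
In the limit $N\to\infty$, the equations of $X_h$ are
$$\dot\bj=\bj\times\nabla_{\bj}h+\be\times\nabla_{\be}h,\qquad\dot\be=\bj\times\nabla_{\be}h+\be\times\nabla_{\bj}h .$$
The first integral $j_z$ generates the rotations about the $z$-axis, whose generator we denote by $\partial_\theta$. Let $\chi=\Im(\bar j_+e_+)$. Direct computation gives
\begin{gather}
\Re(\bar j_+e_+)=-j_ze_z,\qquad \dot e_z=4\chi,\qquad \frac{d}{d\tau}\arg j_+=-2j_z\Bigl(1+\frac{5e_z^2}{|j_+|^2}\Bigr),\label{id1}\\
f_+f_-=j_+^2,\qquad |f_+|^2+|f_-|^2=2|e_+|^2+2|D|,\qquad |D|^2=(1-j_z^2-e_z^2)^2-4j_z^2e_z^2 .\label{id2}
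\end{gather}

We recall the classical phase portrait \cite{Kozai,LZ}. The function $h$ has finitely many critical values, and its levels between $0$ and $2$ are connected. On a regular level, $dh\wedge dj_z$ vanishes only on finitely many circles, the relative equilibria. Outside them, we call \emph{leaves} the connected components of the fibres of $(h,j_z)$. A leaf is either a torus, or a cylinder homoclinic to a relative equilibrium with $\be=0$ and $0<j_z^2<3/5$. The function $e_z$ is non-constant on each leaf. Each component of a regular level contains a torus on which $j_z=0$, and every orbit of this torus passes through a point where
\begin{equation}\label{radial}
\bj=0,\qquad e_+\ne0,\qquad\dot\chi\ne0 .
\end{equation}

The tori form three connected families, one circulating and two librating. Each family accumulates on the cylinders, where by \eqref{id1} the rotation of the node during one period of $e_z$ tends to infinity. By analyticity, almost every torus is ergodic.

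\subsection{Motion of the foci}
We first make an observation. If $D=0$ at a regular point of $h$, one of the unit vectors $\bj\pm\be$ is vertical and the other is not. The velocity of the first one is then a non-zero multiple of their cross product. Taking this point at the time $0$, we get
\begin{equation}\label{Dzero}
|D(\tau)|\ge c|\tau|,\qquad |e_+(\tau)|^2=|e_+(0)|^2+O(\tau^2).
\end{equation}
The second relation holds because $e_z$ is extremal at $\tau=0$ and $h,j_z$ are constant.

\begin{lem}\label{Lorbit}
Every orbit of $X_h$ in a regular level meets $\cZ$ at complex times arbitrarily close to some real time.
\end{lem}
\begin{proof}
The function $D$ is not constant on the orbit. Otherwise $e_z$ is constant by \eqref{id2}, so the orbit is a uniform rotation and $D\equiv0$, against \eqref{Dzero}. By the open mapping theorem, it is now enough to achieve $\varphi>0$.

If $j_z\ne0$ and $j_+\neq0$, the argument of $f_+f_-=j_+^2$ is unbounded by \eqref{id1}, so the foci cannot stay in the closed left half-plane. If $j_z\ne0$ and $j_+=0$, one focus is $-2e_+\ne0$, and it rotates uniformly. If $j_z=0$, then $j_+\not\equiv0$ and $j_+\perp e_+$, so the origin lies between the foci. Either $\varphi>0$ at some real time, or both foci are purely imaginary on an interval. In the second case one of them is non-constant, and it has a positive real part at nearby complex times.
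\end{proof}

A \emph{dip} of level $\lambda>0$ is a segment $[\tau_1,\tau_2]$ of a real orbit of $X_h$ such that $\varphi<\lambda$ in its interior, while its ends lie in $\cZ$ and satisfy $\varphi=\lambda$, $\dot\varphi\ne0$. Nearby orbits have dips of the same level, and their duration $T$ is a smooth function of the orbit. We have
\begin{equation}\label{dT}
\partial_\theta T=\frac{\partial_\theta\varphi}{\dot\varphi}(\tau_1)-\frac{\partial_\theta\varphi}{\dot\varphi}(\tau_2).
\end{equation}

\begin{lem}\label{Ldip}
Every leaf contains a dip with $\partial_\theta T>0$ and a dip with $\partial_\theta T<0$.
\end{lem}
\begin{proof}
Complex conjugation of $(j_+,e_+)$ preserves $\varphi,h,j_z$, and reverses both the flow and $\partial_\theta$. It preserves each leaf, since it acts as a rotation at a point where $\dot e_z=0$. So it suffices to find a dip with $\partial_\theta T\ne0$.

\emph{Tori.} Let $\varrho=\max|f_\pm|$. On the torus, $|j_+|^2$ and $|e_+|^2$ are non-constant affine functions of $e_z^2$. By \eqref{id2},
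$$\varrho^2+\varrho^{-2}|j_+|^4-2|e_+|^2=2|D| .$$
If $\varrho$ were constant on an open set, squaring would equate polynomials in $e_z^2$ of degrees $4$ and $2$. Hence the semi-algebraic function $\varphi$ attains its maximum, which equals $\max\varrho>0$, at finitely many points. At these points $D\ne0$, by \eqref{Dzero} and the inequality $\varrho^2\ge|e_+|^2+|D|$. They therefore belong to $\cZ$. For $\lambda$ slightly below the maximum, $\{\varphi\ge\lambda\}$ is a non-empty finite union of discs with analytic boundaries.

Give the torus a flat metric in which the flow is linear. Apart from finitely many points, the dips define a bijection from the part of the boundary where the flow leaves the discs to the part where it enters them. If $\partial_\theta T$ vanished for all dips, this bijection would be a piecewise translation, taking the outer normal to the inner normal. The total geodesic curvature of the boundary would be zero, which contradicts the Gauss--Bonnet formula.

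\emph{Cylinders.} Near an end of the cylinder, $\be$ and $\dot\be$ are small, while $\sqrt D\approx\pm ij_+$ turns at a non-zero rate. So $\varphi=-e_x+|\Re\sqrt D|$ has a strict local minimum along the orbit, with non-zero one-sided slopes, whenever $\Re\sqrt D=0$. After a rotation by $\pi$ if necessary, the value of this minimum is
$$m=|\Im(\bar e_+\sqrt D)|\,/\,|\sqrt D| .$$
This rotation invariant function tends to $0$ at the end of the cylinder. By \eqref{id1}, it can vanish near this end only where $j_ze_z=0$. Choose a minimum at which $m>0$ and $\dot m\ne0$. Rotating the orbit shifts the time of the minimum, hence its value, at a non-zero rate. For $\lambda$ slightly larger than $m$, the short dip around it has $\partial_\theta T\ne0$.
\end{proof}

\section{Adiabatic Motions}\label{SA}

\subsection{Sliding arcs and excursions}
For the pendulum $\frac12p^2+W(\sigma,w)$ with $w$ frozen, let $W_{top}(w)=\max_\sigma W$. The action of the separatrix is
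$$S(w)=\bigl\langle\sqrt{2(W_{top}-W)}\bigr\rangle ,$$
where $\langle\cdot\rangle$ is the mean over $\sigma$. By Proposition \ref{Pamp}, $V$ and its derivatives up to any fixed order are bounded by
$$M=\delta\ee^{Cs},$$
and $V$ differs from a cosine of amplitude $A$ by $O(\delta^{1.9})$. Where $A\ge\delta^{3/2}$, the pendulum has a single saddle, which is non-degenerate. There $W_{top}$ and $S$ are analytic, and $S=\frac4\pi\sqrt A\,(1+o(1))$.

Define $I_*>0$ by $I_*^2=\delta\exp(-s^{3/2})$. For $I\ge I_*$, let $\cH_I=W_{top}$ on $\{S\ge I\}$. On $\{S<I\}$, let $\cH_I$ be the energy of the rotation of action $I$:
$$\langle p\rangle=I,\qquad p=\sqrt{2(\cH_I-W)} .$$
The function $\cH_I$ is $C^1$, and $d\cH_I$ is the time average of $d_wW$ on the saddle or on this rotation. Hence $X_{\cH_I}=X_{W_0}+O(M)$. The frequency $\omega=\partial_I\cH_I$ is continuous, and vanishes on $\{S\ge I\}$. On $\{S<I\}$ put
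$$g=1-S/I,\qquad\beta=\frac1{g\log^2(2/g)} .$$
The function $\beta$ is bounded below and is integrable with respect to $g$.

\begin{lem}\label{Lpend}
On $\{S<I\}$ we have
$$c\beta\le\partial_I\omega\le C\beta,\qquad|d_w\omega|\le C\beta M/I,\qquad|d_w^2\cH_I|\le C+C\beta M^2/I^2 .$$
\end{lem}
\begin{proof}
Let $\partial$ be a derivative in $w$, and $y=\partial(\cH_I-W)$. Differentiating $\langle p\rangle=I$ gives $\omega=\langle p^{-1}\rangle^{-1}$, $\langle y/p\rangle=0$, and
$$\partial_I\omega=\omega^3\langle p^{-3}\rangle,\qquad\partial\omega=\omega^2\langle yp^{-3}\rangle,\qquad\partial^2\cH_I=\omega\langle p^{-1}\partial^2W\rangle+\omega\langle y^2p^{-3}\rangle .$$
If $g\ge\frac12$, then $p\asymp I$ and $|y|\le2M$, which suffices. Otherwise let $x$ be the distance from $\sigma$ to the saddle, $d=(\cH_I-W_{top})/I^2$ and $L=\log(2+1/d)$. Then $p^2\asymp I^2(d+x^2)$, so $\omega\asymp I/L$, $g\asymp dL$ and $\beta\asymp1/(dL^3)$. The relation $\langle y/p\rangle=0$ gives $|y|\le CM(x+1/L)$. Substitution yields the three estimates.
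\end{proof}

Near a point where $X_{\cH_I}$ is transverse to $\{S=I\}$, we may use $g$ as the independent variable. Since $\beta$ is integrable, the solutions are unique there, depend in a $C^1$ way on their initial points and on $I$, and preserve the volume.

A \emph{sliding arc} is an orbit segment of $X_{W_{top}}$ in $\{S\ge I_*\}$. An \emph{excursion} of level $I$ is an orbit segment of $X_{\cH_I}$ in $\{S\le I\}$ which meets $\{S=I\}$ exactly at its two ends, and transversally. Its \emph{phase} is
$$\Theta=\int\omega\,d\tau .$$
Moving its first point along the orbit of $X_{W_{top}}$ produces a family of excursions, parametrized by $I$. The excursion is \emph{regular} if $d\Theta/dI\ne0$ in this family. This is the condition which will allow us to bring the pendulum back to its saddle.

\begin{lem}\label{Lreg}
For every $T_0$ there is $c>0$ such that each excursion of duration at most $T_0$ with
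$$B:=\int\beta\,d\tau\le cI^2/M^2$$
is regular.
\end{lem}
\begin{proof}
The variation $\partial_Iw$ vanishes at the beginning of the excursion. By Lemma \ref{Lpend} and Gronwall's lemma, $|\partial_Iw|\le CBM/I$. Since $\omega$ vanishes at both ends,
$$\frac{d\Theta}{dI}=\int(\partial_I\omega+d_w\omega\cdot\partial_Iw)\,d\tau\ge B\,\bigl(c'-CBM^2/I^2\bigr)>0 .\qedhere$$
\end{proof}

\subsection{Passing the zeros of the amplitude}
Fix a compact interval $J$ of regular values of $h$. The \emph{flux} of a subset of a transverse hypersurface is the volume which crosses it per unit time. The flux of a set of excursions is the flux of their first points.

\begin{lem}\label{Lflow}
Let $I\in[I_*,2I_*]$ be a regular value of $S$. Almost every orbit of $X_{\cH_I}$ stays in $\Sigma_*$ and crosses $\{S=I\}$ only transversally. For large $N$, the excursions of level $I$ in $\{\cH_I\in J\}$ last less than $1$.
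\end{lem}
\begin{proof}
Let $X=X_{\cH_I}$. We surround the exceptional sets by cut-off functions $\psi$, equal to $1$ near them, such that $\vol(\operatorname{supp}\psi)$ and $\int|X\psi|$ are arbitrarily small. As $\psi$ must vary by $1$ along an orbit which reaches these sets, the first claim will follow. For $\Sigma\setminus\Sigma_*$ such functions exist because the codimension is $2$. For the set of tangency, take
$$\psi=\psi_0\bigl((S-I)/d\bigr)\,\psi_0\bigl(X_{W_{top}}S/d'\bigr),$$
where $\psi_0$ is a bump function. Then $\limsup_{d\to0}\int|X\psi|=O(d')$.

Suppose that, for a sequence $N\to\infty$, some excursion lasts at least $1$. Along the orbit of $X_{W_0}$ with the same first point, we then have $|c_1|\le C\delta\exp(-s^{3/2})$ for $0\le\tau\le1$. Along a subsequence, these orbits converge to an orbit of $X_h$ on a complex neighbourhood of any given real interval. On this neighbourhood $|c_1|\le\delta\ee^{Cs}$. The two-constants theorem gives $|c_1|\le\delta\exp(-cs^{3/2})$ on its compact subsets. This contradicts Lemma \ref{Lorbit} and Proposition \ref{Pamp}(3).
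\end{proof}

\begin{prop}\label{Ploss}
For large $N$ there is a regular value $I_0\in[I_*,2I_*]$ of $S$ such that the non-regular excursions of level $I_0$ in $\{\cH_{I_0}\in J\}$ have flux at most
$$\eta:=\delta\ee^{-cs^2}.$$
\end{prop}
\begin{proof}
We use the following Remez inequality \cite{Brudnyi}. If $G$ is holomorphic on a fixed complex neighbourhood of $\Sigma$, with $|G|\le\ee^L$, $L\ge1$ and $\max_\Sigma|G|\ge1$, then $\vol\{|G|\le t\}\le Ct^{c/L}$ for $0<t<1$. Take
$$G=\delta^{-2}X_{W_0}(c_1c_{-1}).$$
By Proposition \ref{Pamp}, we may take $L=Cs$, and $|G|\ge1$ at any fixed point of $\cZ\cap\Sigma$ where $\dot\varphi\ne0$. So the set $\mathcal E=\{|G|\le2\delta^{1/4}\}$ has volume at most $\ee^{-cs^2}$.

Consider an excursion as in Lemma \ref{Lflow}. The times at which $g\ge\frac12$ contribute at most $C$ to $B$. At the other times $|c_1|\asymp I_*^2$, and along the excursion
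$$\frac{d}{d\tau}\log S=\frac{\delta^2G}{4|c_1|^2}+O(\delta^{0.8}).$$
Since $|\dot G|\le\ee^{Cs}$, the times spent outside $\mathcal E$ are covered by at most $\ee^{Cs}\delta^{-1/4}$ intervals on which $|G|\ge\delta^{1/4}$. On each of them, and while $g\le\frac12$, the function $g$ is monotone with $|\dot g|\ge\delta^{1/4}$. Each interval thus contributes at most $C\delta^{-1/4}$ to $B$, and all together contribute less than $\delta^{-0.6}$.

By Lemma \ref{Lreg}, a non-regular excursion has $B\ge2B_0$, where $B_0=\delta^{-1}\exp(-2s^{3/2})$. The part of it which lies in $\mathcal E$ therefore contributes at least $B_0$. The volume element is the flux element times $d\tau$, so the flux of the non-regular excursions is at most
$$B_0^{-1}\int_{\mathcal E\cap\{S<I\}}\beta\;d\!\vol .$$
As $\beta$ is integrable in $g$, the mean of this expression over $I\in[I_*,2I_*]$ is at most $CB_0^{-1}\vol\mathcal E$. This is less than $\delta\ee^{-cs^2}$ for a smaller $c$.
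\end{proof}

We fix such an $I_0$. We call \emph{basic flow}, and denote by $\Phi^\tau$, the flow of $\cH_{I_0}$. It is defined almost everywhere, it preserves the volume, and it converges to the flow of $X_h$ uniformly on bounded time intervals.

\section{Transitivity}\label{ST}

A path in $\Sigma_*$ is \emph{admissible} if it is a finite succession of sliding arcs in $\{S\ge I_0\}$, of positive durations, joined by regular excursions of levels at least $I_0$.

Let $\Gamma$ be a component of a regular level of $h$, and let $U_0$ be a small open set, relatively compact in $\cZ\cap\Sigma_*$, which meets $\Gamma$. We choose $J$ so that its interior contains $h(\overline{U_0})$. Let $\cR$ be the set of points lying on a sliding arc, or on an excursion of level $I_0$, of some admissible path starting in $U_0$. It is a measurable subset of $\{\cH_{I_0}\in J\}$, and it contains $U_0$ for large $N$.

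Up to a null set, an orbit of the basic flow can leave $\cR$ only by starting a non-regular excursion. Thus $\vol(\Phi^\tau\cR\setminus\cR)\le\eta\tau$ for $\tau\ge0$. The volume is finite and invariant, so we also have
\begin{equation}\label{almost}
\vol(\cR\setminus\Phi^\tau\cR)\le\eta\tau .
\end{equation}

\subsection{The effect of one excursion}
Fix a dip of level $\lambda$ in $\Gamma$. Choose small hypersurfaces $\Pi$ and $\Pi'$ in $\cZ\cap\{\varphi>\lambda\}$, transverse to the flow just before and just after the dip. Put
$$I^2=\delta\ee^{s\lambda},\qquad\text{so that}\qquad\eta=o(I^2).$$
Let $P$ and $P'$ be the transition maps from $\Pi$ into $\Pi'$ of the basic flow and of the flow of $\cH_I$. The two vector fields agree near $\Pi$ and $\Pi'$, so both maps preserve the same flux measure. By Proposition \ref{Pamp} and \eqref{dlogA}, the orbit from $x$ to $P'x$ consists of two sliding arcs and one excursion, with $B\le C$. This excursion is regular by Lemma \ref{Lreg}.

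\begin{lem}\label{Lkick}
There is a smooth vector field $Y$ on $\Pi'$, with $Yh=0$ and $Yj_z=\pm\partial_\theta T$ (the sign being the same for all dips), which has the following property. If $\cA=\cA_N\subset\Pi$ satisfies
$$\flux(P'\cA\setminus P\cA)=o(I^2)$$
in a fixed neighbourhood of the point of $\Pi'$ which follows the dip, then, near this point, every weak limit of the indicator functions of $P\cA$ is non-decreasing along $Y$.
\end{lem}
\begin{proof}
Away from the two ends of the dip, both vector fields differ from $X_{W_0}$ by $O(I^2\ee^{-cs})$, by Proposition \ref{Pamp}(2). Near the ends, the basic vector field is $X_{W_{top}}$, which is $C^1$-close to $X_h$.

For an exact cosine, $\cH_I-W_{top}=I^2H(a)$ with $a=A/I^2$. Here $H$ is a fixed $C^1$ function, with $H(0)=\frac12$ and $H(a)=0$ for $a\ge\pi^2/16$. The other harmonics are exponentially smaller. By \eqref{dlogA}, along the orbit of $\cH_I$ near an end, the difference of the two vector fields times $d\tau$ is therefore
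$$I^2H'(a)\,\frac{X_\varphi}{\dot\varphi}\,da,$$
up to terms whose integral is $o(I^2)$. The measure $H'(a)\,da$ concentrates at the ends, with mass $\frac12$ at $\tau_1$ and $-\frac12$ at $\tau_2$. Variation of constants gives, uniformly almost everywhere,
$$P'x=Px+\tfrac12I^2\bigl(Y(Px)+o(1)\bigr).$$
Here $Y$ is obtained by transporting $(X_\varphi/\dot\varphi)(\tau_1)$ and $-(X_\varphi/\dot\varphi)(\tau_2)$ to $\Pi'$ by the flow of $X_h$, adding them, and projecting along $X_h$. The formulas for $Yh$ and $Yj_z$ follow, using \eqref{dT}. As $P$ and $P'$ preserve the flux, $Y$ is divergence free for the limit flux measure.

For a smooth function $\psi\ge0$ with small support, the hypothesis gives
$$\int_\cA(\psi\circ P'-\psi\circ P)\le o(I^2).$$
Hence a weak limit $\rho$ satisfies $\int\rho\,Y\psi\le0$, which is the claim.
\end{proof}

\subsection{The reachable set}

\begin{prop}\label{Pfull}
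Every point of $\Gamma$ which is not a relative equilibrium has a neighbourhood in which the relative volume of $\cR$ tends to $1$ as $N\to\infty$.
\end{prop}
\begin{proof}
Let $\rho$ be a weak limit of the indicator functions of $\cR$. By \eqref{almost} it is invariant under the flow of $X_h$. Almost every torus being ergodic, it is also invariant under rotations. So, near any compact connected part of a leaf, $\rho$ is a function of $(h,j_z)$.

Take a dip in this leaf, and let $\cA=\cR\cap\Pi$. Then $P'\cA\subset\cR$, up to a null set. Suppose that $x\in\Pi\setminus\cR$ and $Px\in\cR$. A sliding arc of fixed duration before $x$ then lies outside $\cR$, and one after $Px$ lies in $\cR$. By \eqref{almost}, such points $x$ have flux $O(\eta)$. This proves the hypothesis of Lemma \ref{Lkick}. The same argument shows that the weak limit on $\Pi'$ is the trace of $\rho$.

We apply this to the two dips of Lemma \ref{Ldip}. Near the leaf, $\rho$ is both non-decreasing and non-increasing in $j_z$, so it depends only on $h$. The complement of the relative equilibria in $\Gamma$ is connected, and $\rho=1$ on $U_0$. Hence $\rho=1$ near each point of this complement, on a neighbourhood which does not depend on the weak limit chosen.
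\end{proof}

Let now $w_c\in\Gamma$ be a point of the form \eqref{radial} which follows, on the same orbit, a dip with $Yj_z>0$ in the torus $\{j_z=0\}$. Near $w_c$, the equations $\chi=j_z=0$ are equivalent to $\bj=0$, by \eqref{id1}.

\begin{prop}\label{Ptwo}
For large $N$, there are two admissible paths $\gamma_-$ and $\gamma_+$, starting in $U_0$, with the following properties. They coincide until they reach a point of $\Pi$, and they follow the basic flow after $\Pi'$. A bounded time later, they cross $\{\chi=0\}$ near $w_c$, with $j_z<0$ and $j_z>0$ respectively, and they continue for at least one more unit of time.
\end{prop}
\begin{proof}
Let $\mathcal N\subset\Pi'$ be the set of points whose basic orbits make this crossing with $j_z<0$. Its indicator function converges in measure to that of $\{j_z<0\}$. Let $\cA=\cR\cap P^{-1}\mathcal N$. By Proposition \ref{Pfull}, the indicator function of $P\cA$ has the same limit, which is not non-decreasing along $Y$. By Lemma \ref{Lkick}, $\flux(P'\cA\setminus P\cA)\ge cI^2$ in the neighbourhood considered there, for all large $N$.

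As in the last proof, the part of this set which lies in $\mathcal N$ has flux $O(\eta)$. So the points $x\in\cA$ with $P'x\notin\mathcal N$ have flux at least $cI^2/2$. Discard those for which one of the two continuations leaves $\Sigma_*$, or meets a non-regular excursion of level $I_0$, in the bounded time concerned. This removes a flux $O(\eta)$. Any remaining point gives the two paths.
\end{proof}

\section{Shadowing}\label{SS}

From now on $N$ and $\nu$ are fixed, constants may depend on them, and $\mu\to0$.

\subsection{Admissible paths are shadowed}
Fix an admissible path $\gamma:[\tau_a,\tau_b]\to\Sigma_*$. Near its sliding arcs, let $K_{top}(w)$ be the value of $K$ at its saddle, and let $\Delta=K-K_{top}$. By the Morse lemma there are coordinates $(u,v)$ near the saddle, smooth in $w$ and $\varepsilon$, such that $\Delta=uv$. In these coordinates \eqref{NF} gives
\begin{equation}\label{block}
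u'=bu+O(\varepsilon),\qquad v'=-bv+O(\varepsilon),
\end{equation}
where $b$ is a positive function. The \emph{block} is the square $|u|,|v|\le r$, with $r$ small and fixed. We choose the signs so that the upper separatrix leaves it through $u=r$ and comes back through $v=r$.

A \emph{crossing family} at the time $\tau$ is a continuous one-parameter family of solutions which, at this time, lie in the block and join the side $u=-r$ to the side $u=r$.

\begin{prop}\label{Pshadow}
For each $d>0$ there is $d'>0$ such that the following holds for small $\mu$. Every crossing family at the time $\tau_a$, whose members are $d'$-close to $\gamma(\tau_a)$ in the variable $w$, contains a crossing family at the time $\tau_b$ whose members stay $d$-close to $\gamma$ on $[\tau_a,\tau_b]$.
\end{prop}
\begin{proof}
\emph{Sliding.} By \eqref{block}, during a stay of fast duration $t$ in the block, the integral of $|u|+|v|$ is $O(r+\varepsilon t)$. So $w$ follows the flow of $W_{top}$ with an error $O(\varepsilon)$.

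We use Wa\.zewski's argument. Solutions can leave the block only through the sides $u=\pm r$, and they do so transversally. Suppose that the members of a continuous family are in the block at times which depend continuously on the parameter and precede $\tau$, and that the two extreme members leave through opposite sides by the time $\tau$. The parameters for which the exit occurs strictly before $\tau$ form two disjoint open sets, one for each side. An interval of the complement which joins their closures, or the corresponding extreme members, is a crossing family at the time $\tau$.

\emph{One turn near the separatrix.} From \eqref{NF},
$$\Delta'=\varepsilon X_{K_{top}}\Delta+O(\varepsilon^3),$$
and $d_w\Delta$ vanishes at the saddle. The integral of $X_{W_{top}}(W-W_{top})$ along the upper separatrix, in the fast time, is $-2\pi\dot S$, where $\dot S=X_{W_{top}}S$.

Let $\zeta=C_1r$, with $C_1$ a large constant. By \eqref{block}, a solution which enters through $v=r$ with $|\Delta|\ge\zeta\varepsilon$ leaves after a fast time $O(\log(1/|\Delta|))$. It leaves through $u=r$ if $\Delta>0$, and through $u=-r$ if $\Delta<0$. During this passage $\Delta$ changes by $O(\varepsilon r)$. While $|\Delta|\le r^2$, the increment of $\Delta$ from an exit through $u=r$ to the next entry is
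\begin{equation}\label{turn}
-\varepsilon\bigl(2\pi\dot S+O(r)\bigr).
\end{equation}
We take $r$ so small that $\zeta$ and these errors are much smaller than $|\dot S|$ at the ends of the excursions of $\gamma$.

\emph{Leaving the saddle.} Let $[\tau_1,\tau_2]$ be an excursion of $\gamma$. Take a crossing family at the time $\tau_1$ whose members have stayed in the block for a positive slow time, so that $v=O(\varepsilon)$. For a small $\ell>0$, it contains a subfamily whose members leave through $u=r$ at times filling $[\tau_1,\tau_1+\ell]$. At the exit, $\Delta=O(\varepsilon r)$.

As $\dot S<0$, formula \eqref{turn} shows that these solutions keep rotating, and that $\Delta$ increases by at least $c\varepsilon$ at each turn. It reaches a small value $\Delta_0$ after $O(\Delta_0/\varepsilon)$ turns, in a slow time $O(\Delta_0\log(1/\Delta_0))$. While $\Delta\ge\Delta_0$, the usual averaging theorem with one fast angle applies. Near $\tau_2$ we have $\dot S>0$, and the same bounds hold while $\Delta$ decreases from $\Delta_0$ to $\zeta\varepsilon$.

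Let $\varepsilon\to0$, and then $\Delta_0\to0$. We find that each member follows the excursion which starts at its own exit point. Moreover, if $k(x)$ is the number of turns made by the member $x$ before it enters the block, near $\tau_2$, with $\Delta\le\zeta\varepsilon$, then $2\pi\varepsilon k(x)$ differs from the phase of this excursion by $o(1)$. The excursion of $\gamma$ is regular. So, if the errors accumulated before $\tau_1$ are small enough compared with $\ell$, we get $\max k-\min k\to\infty$.

\emph{Returning to the saddle.} Let $k=\min k(x)$, and let $\Delta_k(x)$ be the value of $\Delta$ at the entry which ends the $k$-th turn. For small $\ell$, it is defined and continuous on the whole subfamily. Start from a member $x_0$ with $k(x_0)\ge k+2$, and move along the family to the first $x_1$ at which $\Delta_k=\zeta\varepsilon$. All the members between $x_0$ and $x_1$ make one more turn. We have $\Delta_{k+1}(x_0)>\zeta\varepsilon$, while $\Delta_{k+1}(x_1)<-\zeta\varepsilon$ by \eqref{turn}.

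Take an interval on which $\Delta_{k+1}$ goes from $\zeta\varepsilon$ to $-\zeta\varepsilon$ and stays between these values. Its members enter the block near the time $\tau_2$, and its two extreme members leave at once through opposite sides. The first step gives a crossing family at the end of the next sliding arc.

The errors tend to $0$ with $\ell$ and with the previous errors. We choose the numbers $\ell$ successively, from the last excursion to the first, and finally $d'$.
\end{proof}

\subsection{Conclusion}
Almost every quadrupolar orbit is dense in a torus with $j_z\ne0$, and such a torus meets $\cZ$. Given $U$, we may thus choose $U_0\subset\cZ\cap\Sigma_*$ so that the flow of $X_h$, for a fixed negative time, takes a neighbourhood of $\overline{U_0}$ into a compact subset of $U$. We may have to replace $\Gamma$ by a nearby component, which in the case of Theorem \ref{T2} still meets $U'$. By Lemma \ref{Lav}, it suffices to construct solutions which start in this neighbourhood.

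\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{Pfull}, for large $N$ some admissible path $\gamma$ starts in $U_0$ and meets $U'$. Apply Proposition \ref{Pshadow} to the family $w=\gamma(\tau_a)$, $v=0$, $|u|\le r$. Along the resulting solution, the semi major axes vary by $O(\sqrt\mu)$ and $e_2=e_*+O(1/N)$, which gives \eqref{elements}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take the paths $\gamma_\pm$ of Proposition \ref{Ptwo}, starting at the time $0$. Let $\tau_1$ be the time at which they reach $\Pi$, and $\tau_c$ the time at which $\gamma_-$ crosses $\{\chi=0\}$ near $w_c$. The difference $\tau_c-\tau_1$ is bounded independently of $N$. Let $\vartheta_0>0$ be small and independent of $N$, and extend the paths backwards by a sliding arc of duration $\vartheta_0$.

The restrictions of $\gamma_\pm$ to $[\tau_c-\vartheta_0,\tau_c+\vartheta_0]$ are disjoint, by uniqueness for the basic flow, and each meets $\{\chi=0\}$ once. So there is a continuous function $\psi$ on $\Sigma$ which equals $j_z$ on $\{\chi=0\}$, is negative on the first restriction, and is positive on the second.

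Consider the rectangle of initial conditions
$$w=\gamma_\pm(\vartheta),\qquad v=0,\qquad (u,\vartheta)\in[-r,r]\times[-\vartheta_0,0],$$
with $l_2$ fixed. We let the slow time of each solution start at the value $\vartheta$. Let $\mathcal B$ be the closed set of parameters for which $w$ stays within a small distance $d$ of the common path up to the time $\tau_1$. Suppose that none of these solutions has a collision before the time $\tau_c+1$.

Along these solutions $\be\ne0$, so the successive passages at the inner pericentre depend continuously on the parameters. The inner mean motion is $N+O(\sqrt\mu)$ until $\tau_1$, and afterwards it is controlled by Lemma \ref{Lav}. Hence there is an integer $k$ such that, on all of $\mathcal B$, the $k$-th passage occurs at a slow time within $\vartheta_0/4$ of $\tau_c+\vartheta+\vartheta_0/2$. Let $w_*:\mathcal B\to\Sigma$ be the osculating inner ellipse at this passage. This map is continuous. By Lemma \ref{Lav} and \eqref{radial}, its values are close to $w_c$, and $\chi\circ w_*$ has opposite signs on the sides $\vartheta=-\vartheta_0$ and $\vartheta=0$.

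Take any path in the rectangle from $u=-r$ to $u=r$. By Wa\.zewski's argument and Proposition \ref{Pshadow}, it contains a crossing family at the time $\tau_1$ which lies in $\mathcal B$. If the tolerances are small enough, this family contains one solution which shadows $\gamma_-$ and one which shadows $\gamma_+$. So $\psi\circ w_*$ vanishes somewhere on it.

The closed set $\{x\in\mathcal B:\psi(w_*(x))=0\}$ thus meets every path between two opposite sides of the rectangle. It therefore contains a continuum joining the two other sides. At some point of this continuum $\chi(w_*)=0$. There $j_z=\psi=0$, hence $\bj=0$. A passage at the pericentre with zero angular momentum is a collision, which contradicts our assumption.

Thus some solution with parameters in $\mathcal B$ ends in a collision before the slow time $\tau_c+1$. By Lemma \ref{Lav} it satisfies \eqref{elements}, so the collision is between the bodies $0$ and $1$.
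\end{proof}

\appendix
\section{Estimation of the perturbing function}\label{App}

We prove Proposition \ref{Pamp} by locating complex singularities, following the method of Darboux and Poincar\'e \cite[Chapter VI]{Poincare}. Since $e_2=e_*+O(1/N)$, replacing $e_*$ by $e_2$ in $\delta$ and $s$ changes the formulas by bounded factors. We therefore compute with $e_2=e_*$.

\subsection{The outer integral}
Let $Z,\tilde Z$ be the coordinates $x\pm iy$ of $Q_2$. With $u_2$ the eccentric anomaly,
$$Z,\tilde Z=\cos u_2-e_*\pm i\sqrt{1-e_*^2}\,\sin u_2,\qquad l_2=u_2-e_*\sin u_2 .$$
These functions of $l_2$ are analytic in $|\Im l_2|<\xi$ and continuous on the closed strip. Their product is $(1-e_*\cos u_2)^2$. In the upper half of the strip, it vanishes only at $l_2=i\xi$ modulo $2\pi$, where $\cos u_2=1/e_*$.

At this point $\tilde Z=2(1-e_*^2)/e_*=:\tilde Z_*$. Both $Z$ and $l_2-i\xi$ have a double zero in $u_2$, with second derivatives $-e_*$ and $i\sqrt{1-e_*^2}$. Put $l_2=i\xi-i\kappa\alpha X$, with $\Re X>0$. Then
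$$\ee^{iNl_2}=\delta\ee^{sX},\qquad Z=\alpha X\bigl(1+O(\sqrt{\alpha X})\bigr).$$

Let $\alpha z,\alpha\tilde z$ be the coordinates $x\pm iy$ of $Q_1$, and $\alpha z_3$ its third coordinate. We allow $z,\tilde z,z_3$ to be bounded complex numbers. We have
$$|Q_2-Q_1|^2=(Z-\alpha z)(\tilde Z-\alpha\tilde z)+\alpha^2z_3^2 .$$
In the upper half of the strip this can vanish only for bounded $X$, where it equals
$$\alpha\tilde Z_*\bigl(X-z+O(1/s)\bigr).$$
So, for any fixed $d>0$, the contour of
$$\mathcal J_k=\int_0^{2\pi}R\,\ee^{ikNl_2}\,dl_2\qquad(k\ge1)$$
can be moved to the line $\Re X=\max(\Re z,0)+d$. On this line $R$ is bounded by a power of $s$. Thus
\begin{equation}\label{Jbound}
|\mathcal J_k|\le s^C\delta^k\exp\bigl(ks(\max(\Re z,0)+d)\bigr).
\end{equation}
Negative $k$ are treated in the lower half of the strip. Integration over the inner orbit gives assertion (1).

Suppose now that $\Re z\ge2d$, and move the contour to $\Re X=d$. It is caught by a single square root branch point $X_0=z+O(1/s)$, which is analytic in $z,\tilde z,z_3$. The integral around it gives, by Watson's lemma,
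\begin{equation}\label{Jasym}
\mathcal J_1=C_*\,\delta\,s^{-3/2}\,\ee^{sX_0}\bigl(1+O(1/s)\bigr),\qquad C_*\ne0 .
\end{equation}
The factor $\ee^{s(X_0-z)}$ is analytic, and bounded above and below.

\subsection{The inner integral}
If $\be\ne0$, put $\mathbf a=\be/|\be|$ and $\mathbf b=\bj\times\mathbf a$. The inner ellipse is
$$Q_1=\alpha(-\be+\mathbf a\cos u_1+\mathbf b\sin u_1),\qquad l_1=u_1-|\be|\sin u_1 .$$
These formulas are analytic through $\bj=0$. Near $\be=0$, analytic formulas are obtained by shifting the origins of $u_1$ and $l_1$.

The squares of the components $x+iy$ of an orthonormal frame add up to zero. Hence $a_+^2+b_+^2=e_+^2-j_+^2=D$. For $D\ne0$, we can therefore write
$$z=-e_++\sqrt D\,\cos(u_1-u_0)$$
with some complex $u_0$. On the line $\Im u_1=\Im u_0$, the point $z$ runs over the segment $[f_-,f_+]$. If $D=0$, then $z+e_+$ is a multiple of $\ee^{\pm iu_1}$, and it is arbitrarily small on a distant horizontal line. In both cases, the same line serves for all nearby $w$ with a small error. We move the contour of the integral
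$$\int_0^{2\pi}\mathcal J_1\,\ee^{-il_1}\frac{dl_1}{du_1}\,du_1$$
to this line. Estimate \eqref{Jbound} and compactness give assertion (2).

Near a point of $\cZ$, choose the root so that $f=f_+$. On the line, $\Re z$ has a unique maximum, at $u_0$, which is non-degenerate and positive. At this point
$$\frac{dl_1}{du_1}=1-\frac{e_+}{\sqrt D}=\frac f{\sqrt D}\ne0 .$$
Laplace's method, with \eqref{Jasym} near $u_0$ and \eqref{Jbound} elsewhere, shows that the integral is $\delta s^{-2}\ee^{sf}$ times an analytic factor bounded above and below. The normalization of $W$ divides it by a quantity of order $\alpha^2\asymp s^{-4}$. This proves assertion (3). \qed

\begin{thebibliography}{99}

\bibitem{CL} A.~Chenciner and J.~Llibre. A note on the existence of invariant punctured tori in the planar circular restricted three-body problem. \emph{Ergodic Theory Dynam. Systems}, 8:63--72, 1988.

\bibitem{Fejoz} J.~F\'ejoz. Quasiperiodic motions in the planar three-body problem. \emph{J. Differential Equations}, 183:303--341, 2002.

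\bibitem{Zhao} L.~Zhao. Quasi-periodic almost-collision orbits in the spatial three-body problem. \emph{Comm. Pure Appl. Math.}, 68, 2015. arXiv:1308.2484.

\bibitem{Marchal} C.~Marchal. Collisions of stars by oscillating orbits of the second kind. \emph{Acta Astronautica}, 5:745--764, 1978.

\bibitem{Alekseev} V.~M. Alekseev. Final motions in the three-body problem and symbolic dynamics. \emph{Uspekhi Mat. Nauk}, 36(4):161--176, 1981.

\bibitem{GKZ} M.~Guardia, V.~Kaloshin and J.~Zhang. Asymptotic density of collision orbits in the restricted circular planar 3 body problem. \emph{Arch. Ration. Mech. Anal.}, 233:799--836, 2019.

\bibitem{Kozai} Y.~Kozai. Secular perturbations of asteroids with high inclination and eccentricity. \emph{Astron. J.}, 67:591--598, 1962.

\bibitem{LZ} M.~Lidov and S.~Ziglin. Non-restricted double-averaged three body problem in Hill's case. \emph{Celestial Mech.}, 13:471--489, 1976.

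\bibitem{Arnold} V.~I. Arnold. Instability of dynamical systems with several degrees of freedom. \emph{Soviet Math. Dokl.}, 5:581--585, 1964.

\bibitem{FGKR} J.~F\'ejoz, M.~Guardia, V.~Kaloshin and P.~Rold\'an. Kirkwood gaps and diffusion along mean motion resonances in the restricted planar three-body problem. \emph{J. Eur. Math. Soc.}, 18:2315--2403, 2016.

\bibitem{GKMR} M.~Guardia, V.~Kaloshin, P.~Mart\'in and P.~Rold\'an. Stochastic behavior along mean motion resonances in the restricted planar 3-body problem. arXiv:2603.19894.

\bibitem{CG} M.~Capi\'nski and M.~Gidea. Arnold diffusion in the full three-body problem. arXiv:2504.09273.

\bibitem{DKRS} A.~Delshams, V.~Kaloshin, A.~de~la Rosa and T.~M. Seara. Global instability in the restricted planar elliptic three body problem. \emph{Comm. Math. Phys.}, 366:1173--1228, 2019.

\bibitem{GPS} M.~Guardia, J.~Paradela and T.~M. Seara. A degenerate Arnold diffusion mechanism in the restricted 3 body problem. arXiv:2302.06973.

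\bibitem{GP} M.~Guardia and J.~Paradela. Partially hyperbolic dynamics in the 3-body problem. arXiv:2512.02133.

\bibitem{CFG} A.~Clarke, J.~F\'ejoz and M.~Guardia. Why are inner planets not inclined? arXiv:2210.11311.

\bibitem{Wisdom} J.~Wisdom. A perturbative treatment of motion near the 3/1 commensurability. \emph{Icarus}, 63:272--289, 1985.

\bibitem{Neishtadt} A.~I. Neishtadt. On the change in the adiabatic invariant on crossing a separatrix in systems with two degrees of freedom. \emph{J. Appl. Math. Mech.}, 51:586--592, 1987.

\bibitem{Bolotin} S.~Bolotin. Local adiabatic invariants near a homoclinic set of a slow--fast Hamiltonian system. \emph{Proc. Steklov Inst. Math.}, 310:12--24, 2020.

\bibitem{BG} N.~Br\"annstr\"om and V.~Gelfreich. Drift of slow variables in slow-fast Hamiltonian systems. \emph{Physica D}, 237, 2008. arXiv:0710.1576.

\bibitem{Moeckel} R.~Moeckel. Generic drift on Cantor sets of annuli. In \emph{Celestial Mechanics}, Contemp. Math. 292, pages 163--171. Amer. Math. Soc., 2002.

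\bibitem{GLS} M.~Gidea, R.~de~la Llave and T.~M. Seara. A general mechanism of diffusion in Hamiltonian systems: qualitative results. \emph{Comm. Pure Appl. Math.}, 73:150--209, 2020.

\bibitem{AKN} V.~I. Arnold, V.~V. Kozlov and A.~I. Neishtadt. \emph{Mathematical Aspects of Classical and Celestial Mechanics}. Springer, third edition, 2006.

\bibitem{Brudnyi} A.~Brudnyi. Local inequalities for plurisubharmonic functions. \emph{Ann. of Math.}, 149:511--533, 1999.

\bibitem{Poincare} H.~Poincar\'e. \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, volume~I. Gauthier-Villars, 1892.

\end{thebibliography}
\end{document}
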